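\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\eGL}{e_{\mathrm{GL}}}
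\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{extthm}{Theorem}
\renewcommand{\theextthm}{\Alph{extthm}}

\begin{document}

\title{On the radiative separation of two Ginzburg-Landau vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two vortices of degree one of the planar Gross-Pitaevskii equation rotate around each other and emit sound. Ovchinnikov and Sigal predicted in 1998 that their distance therefore grows like $t^{1/6}$ as $t\to+\infty$. We construct a solution in the energy space of degree two which obeys this law for all large times. It consists of two vortices at distance $2(3\pi t)^{1/6}$ to leading order, of a linear outgoing wave, and of a remainder which tends to zero in the energy norm. The main ingredient is a transparency estimate for the emitted wave, which is large and decays only at the critical rate.
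\end{abstract}

\section{Introduction}

The Gross-Pitaevskii equation in the plane,
\begin{equation}\label{GP}
i\p_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0,
\end{equation}
is the Hamiltonian flow of the Ginzburg-Landau energy, whose density is
$$\eGL(\Psi):=\tfrac12|\na\Psi|^2+\tfrac14(1-|\Psi|^2)^2.$$
Its basic stationary solutions are the vortices $V_D=\rho_D(r)e^{iD\theta}$. They satisfy $1-\rho_D^2=D^2r^{-2}+O(r^{-4})$ at infinity, and this expansion can be differentiated~\cite{CEQ}.

Gravejat, Pacherie and Smets~\cite{GPS} proved that a renormalized energy is coercive around $V_1$, so that a single vortex is orbitally stable for all time. They asked whether such estimates could help to describe several vortices beyond the usual time scale, on which the point-vortex law holds~\cite{CJ,LX,BJS,JS}. For two vortices of degree one located at $\pm ae^{i\vt}$, this law states that $a$ is constant and that $\vt'=a^{-2}$.

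This periodic motion is not expected to last. The rotating pair emits sound, and its energy $-2\pi\log a$ can only decrease if the vortices move apart. Formally the radiated power is $\pi^2a^{-6}$, which gives $(a^6)'=3\pi$. The growth $a\sim t^{1/6}$ was predicted by Ovchinnikov and Sigal~\cite{OS1,OS2} (see~\cite{Kl} for classical fluids and~\cite{KBT} for numerical evidence). Del Pino, Juneman and Musso~\cite{dPJM} justified the first acoustic correction to the point-vortex law for times of order $a^2$, and recorded the $t^{1/6}$ law as an open problem. The distance only starts to change at times of order $a^6$, and the prediction concerns the limit $t\to+\infty$, in which the radiated energy is unbounded.

Our goal is to establish this behaviour, for all large times. We work in the analogue for degree two of the energy space of~\cite{GPS},
$$E_2:=\big\{\Psi\in H^1_{\rm loc}(\R^2)\text{ s.t. }\eGL(\Psi\bar V_2)\in L^1(\R^2)\big\}.$$
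Any $\Psi_0\in E_2$ generates a unique solution in $C^0(\R,\Psi_0+H^1)$, and the flow is globally well-posed in $V_2+H^k$ for $k\ge1$, where it conserves the renormalized energy $\cE$. This follows from~\cite{BS} and from Appendices B and C of~\cite{GPS}, whose arguments on this point do not depend on the degree. Sound is described by the linearized system for the density and the phase,
\begin{equation}\label{lin}
\p_t\nu+2\Delta\phi=0,\qquad \p_t\phi+L\nu=0,\qquad L:=1-\tfrac12\Delta .
\end{equation}

\begin{thm}\label{main}
Let $\varsigma>0$. There exist an even solution $\Psi$ to~\eqref{GP} with values in $E_2$, Lipschitz functions $a$ and $\vt$, and a real function $\alpha$, such that, as $t\to+\infty$,
$$a(t)=(3\pi t)^{\frac16}\big(1+O(t^{-\frac13+\varsigma})\big),\qquad \vt'(t)=a(t)^{-2}\big(1+O(t^{-\frac13+\varsigma})\big),$$
and
$$\sup_{|y|\le t^2}\big\|e^{-i\alpha(t)}\Psi_t-V_1(\cdot-ae^{i\vt})\,V_1(\cdot+ae^{i\vt})\big\|_{H^1(B(y,1))}=O(t^{-\frac13+\varsigma}).$$
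Moreover, there is a solution $(\nu_1,\phi_1)$ to~\eqref{lin} on $\R\times(\R^2\setminus\{0\})$ such that
$$\int_{|x|\ge t^{1/3}}\eGL\Big(\frac{\Psi_t}{V_2\,(1+\nu_1/2)\,e^{i\phi_1}}\Big)=O(t^{-\frac23+2\varsigma}).$$
\end{thm}

The wave $(\nu_1,\phi_1)$ is the outgoing field of the quadrupole $a^2e^{2i\vt}$, given by~\eqref{wave} below. Theorem~\ref{main} concerns one solution of~\eqref{GP} with fixed core size, and involves no limit other than $t\to+\infty$.

Theorem~\ref{main} is an existence result. We do not prove that this behaviour is stable under perturbations of the initial datum. In the energy space, such a statement would have to account for the travelling waves of arbitrarily small energy that a perturbation may contain.

\medskip

We identify $\R^2$ with $\mathbb C$, and write $x=re^{i\theta}$, $x^\perp=(-x_2,x_1)$ and $\ip{d}=(1+d^2)^{1/2}$. The bracket $\ip{\cdot,\cdot}$ is the real scalar product of $\mathbb C$ or of $L^2$. We fix a smooth non-increasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set $\chi_\varrho:=\chi(r/\varrho)$. The operators $P_k$ and $P_{\le k}$ are smooth localizations to the frequencies $|\xi|\approx k$ and $|\xi|\ls k$. The dispersion relation of~\eqref{lin} is the odd function $\Omega(k)=k\sqrt{2+k^2}$. Its inverse is denoted by $k(\tau)$, and $H:=\Omega(|\na|)$.

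\section{Strategy for the proof}

This section introduces the objects of the proof, states the main estimates, and deduces Theorem~\ref{main} from them. The estimates are proved in the later sections.

We fix a small number $0<\sigma<\varsigma/2$, then $\sigma':=\frac{11}{10}\sigma$ and $\eta:=\sigma^4$, and finally a large time $t_0$. We set
$$\fm:=t^{-\frac13+\sigma},\qquad R:=t^{\frac13-\eta}.$$
The notation $A\la B$, or $A=O^*(B)$, means that $|A|\ls t^{C\eta}B$. The notation $A\ll B$ means that $|A|\ls t^{-c}B$. Here $c>0$ may depend on $\sigma$, while the constants $C$ in exponents do not. A quantity is \emph{negligible} if it decays faster than any power of $t$ (and of $r$, for a function), and $o(1)$ refers to $t_0\to+\infty$. We shall always have $a\approx t^{1/6}$, so that $O^*(a^{-2})\ll\fm$. No constant depends on the final time $T_*$ below.

\subsection{Concerning the radiation and the approximate solution}

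Let $T_*>t_0$. A pair $h=(h_1,h_2)$ of continuous functions on $[t_0,T_*]$, extended by zero, is \emph{admissible} if
\begin{equation}\label{adm}
|h_1(t)|\le t^{3\sigma},\qquad\int_t^{2t}|h_1|\le t^{\frac23+\sigma'},\qquad|h_2(t)|\le t^{-\frac23+\eta},
\end{equation}
for $t\ge t_0$. It defines a trajectory on $(0,\infty)$ by
$$(a^6)'=3\pi+h_1,\qquad\vt'=a^{-2}+h_2,\qquad a(t_0)^6=3\pi t_0,\quad\vt(t_0)=0.$$
In particular, $a^6=3\pi t+O(t^{2/3+\sigma'})$.

Let $\mathsf h(\varrho):=\frac{i\pi}4\varrho^2H_2^{(1)}(\varrho)=1+O(\varrho^2)$, where $H_2^{(1)}$ is the Hankel function. The outgoing quadrupole solution of~\eqref{lin} with frequency $\tau>0$ is $(\nu,\phi)=e^{-i\tau t}\mathsf q_\tau$, with
$$\mathsf q_\tau:=\Big(\frac{i\tau}{1+k(\tau)^2/2},\,1\Big)\frac{\mathsf h(k(\tau)r)}{r^2}e^{2i\theta}.$$
Take a dyadic partition of unity $(\chi^S)$ in time, with $\chi^S$ supported in $[S/2,2S]$, and $P\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$. The letter $\omega$ always stands for $S^{-1/3}$. We define
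\begin{equation}\label{wave}
p_S(\tau):=\frac{P(\tau/\omega)}{2\pi}\int\chi^Sa^2e^{-2i\vt}e^{i\tau s}\,ds,\qquad(\nu^S,\phi^S):=\Im\int e^{-i\tau t}p_S(\tau)\,\mathsf q_\tau\,d\tau,
\end{equation}
and $(\nu_1,\phi_1):=\sum_{S\ge t_0/8}(\nu^S,\phi^S)$. We call $\phi^S$ the \emph{band} emitted at times of order $S$. We also set $W_1:=(\nu_1,\na\phi_1)$ and $(\nu_*,\phi_*):=\Im(a^2e^{-2i\vt}\mathsf q_{2/a^2})$.

\begin{prop}\label{p:wave}
For $t\ge t_0$, the following bounds hold, also after differentiation in $\theta$.

$(i)$ For $R/4\le r\le2R$, with a gain $O^*(a^{-2})$ for each derivative in $r$,
$$|\phi_1-\phi_*|+a^2|\nu_1-\nu_*|\la a^{-4},\qquad|(\p_t+a^{-2}\p_\theta)\phi_1|+a^2|(\p_t+a^{-2}\p_\theta)\nu_1|\la a^{-6}.$$

$(ii)$ For $R/4\le r\le t/2$, we have $|\na^l\phi_1|+t^{1/3}|\na^l\nu_1|\la t^{-1/6-l/3}r^{-1/2}$.

$(iii)$ The band $S$ is negligible unless $t-3S\le r\le2t-S/4$. On $\{r\ge t/100\}$,
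\begin{gather*}
\|\phi_1\|_\infty\ls t^{-\frac35+\sigma},\qquad\|W_1\|_\infty\ls t^{-\frac45+\sigma},\qquad\|\na W_1\|_\infty\ls t^{-1+\frac23\sigma},\\
\|W_1\|_2\ls\log t,\qquad\|\phi_1\|_4^2\la t^{-\frac13},\qquad\|\phi_1\|_5^2\la t^{-\frac8{15}},\qquad\|\na W_1\|_{10}\ls t^{-\frac45}.
\end{gather*}
These bounds hold for the sum of the norms of the bands, and for higher derivatives.
\end{prop}

The quadratic self-interaction of this wave has size about $1/t$ in $L^2$. We remove it by a normal form in the sense of Shatah~\cite{Sh}. Lemma~\ref{l:nf} below provides $(\nu_2,\phi_2)$, supported in $r\ge t/16$, such that
\begin{equation}\label{W2}
\begin{split}
\na(\p_t\phi_2+L\nu_2)&=-2\na|\na\phi_1|^2,\\
L(\p_t\nu_2+2\Delta\phi_2)&=-2\nu_1\Delta\phi_1+2\dv(\na^2\phi_1\na\nu_1),
\end{split}
\end{equation}
up to $O^*(t^{-4/3})$ in $L^2\cap L^\infty(r\ge t/16)$. We set $(\nu,\phi):=(\nu_1+\nu_2,\phi_1+\phi_2)$ and
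$$U^\sharp:=(|V_2|^2+\nu)^{1/2}e^{i(2\theta+\phi)}.$$
Near the pair, and for $\vt=0$, we let $V_\pm:=V_1(\cdot\mp a)$, $\fn:=-4x_2^2/|x^2-a^2|^2$, and
$$U^\flat:=V_+V_-\exp\Big(\tfrac12|V_+V_-|^2\fn+(1-\chi_{2a})\Big(\frac{\nu_*}2-\frac{\cos2\theta}{r^2}+i\Big(\phi_*-\frac{a^2\sin2\theta}{r^2}\Big)\Big)\Big).$$
For general $\vt$, we replace it by $e^{2i\vt}U^\flat(e^{-i\vt}x)$, so that $\p_\vt U^\flat=-(\p_\theta-2i)U^\flat$. The approximate solution $U=\rho e^{i\Phi}$ is equal to $U^\flat$ for $r\le R/2$ and to $U^\sharp$ for $r\ge R$. In between, $\rho^2$ and $\Phi$ are interpolated by means of $\chi_{R/2}$. The function $U$ is even and belongs to $V_2+H^\infty$.

Let $u$ be the solution to~\eqref{GP} with $u(T_*)=U(T_*)$, and let $d$ be the distance to the points $\pm ae^{i\vt}$. We set
$$\eps:=e^{-i\alpha}u-U,\qquad w:=1+(1-\chi(d))\frac\eps U,\qquad\fe:=\eGL(w)+1_{d\le2}\big(|\na\eps|^2+|\eps|^2+|\eps|^4\big),$$
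and we measure the error by
$$\|\eps\|^2:=\min_{\alpha\in\R}\int\fe,\qquad\sE:=\int_{d\ge2a^{1/4}}\eGL(w).$$
For any quantity $Q$, we write $[Q]:=Q(u)-Q(U)$. \emph{From now on, all the estimates on $u$ are stated on an interval $[t_1,T_*]$ on which $\|\eps\|\le\fm$, and $I$ is a subinterval contained in some $[T,2T]$, with $T\ge t_0$.}

\subsection{Concerning the modulated energy}

Set $n(u):=|u|^2-1$, $j(u):=\ip{iu,\na u}$ and $\T(u):=2\ip{\na u\otimes\na u}+\frac12n^2\,{\rm Id}$. Equation~\eqref{GP} implies
\begin{equation}\label{light}
\p_tn+2\dv j=0,\qquad\p_tj+\na Ln+\dv\T=0,
\end{equation}
which is Lighthill's acoustic analogy~\cite{Li}. Given a vector field $b$ and a function $\mu$, the functional $\cP_{b,\mu}:=\int b\cdot j+\frac12\int\mu n$ satisfies $\cP_{b,\mu}'(u)=iK_{b,\mu}u$, where $K_{b,\mu}:=-2b\cdot\na-\dv b-i\mu$. Its derivative along the flow is
\begin{equation}\label{Pdot}
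\dot\cP_{b,\mu}:=\int\T:\na b+\int j\cdot(\p_tb+\na\mu)+\int n\,\big(L\dv b+\tfrac12\p_t\mu\big).
\end{equation}

We use three such functionals. The localized angular momentum $\cM$ corresponds to $(\frac12\chi_Rx^\perp,-2\chi_R)$. The pairing $\cW$ with the wave corresponds to
$$b_W:=(1-\chi_R)\na\phi+\chi_R'\,(\p_\theta^{-1}\p_r\phi)\,x^\perp,\qquad\mu_W:=(1-\chi_R)L\nu,$$
where the second term ensures that $\dv b_W=(1-\chi_R)\Delta\phi$. The third one, $\cA$, measures the angle of the pair and is defined in Section~\ref{s:mod}. We then set
$$\cG:=\cE-a^{-2}\cM-\cW,\qquad X:=[\cG].$$
Correcting the energy by fields which transport the approximate solution is an idea already used in~\cite{dPJM}. Here these fields describe a rigid rotation up to the radius $R$, which is slightly less than one wavelength, and they follow the wave beyond.

The role of the modulation parameters is to enforce $[\cM]=[\cA]=0$.

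\begin{prop}\label{p:mod}
There exist a functional $\cS$ and a number $\varkappa=O^*(a^{-2})$ such that
\begin{align*}
[\cM]'&=\tfrac\pi3a^{-4}\big(1+O^*(a^{-2})\big)h_1+O^*(a^{-2})h_2+[\dot\cM]+O^*(a^{-6}),\\
[\cA]'&=-2\pi a^2\big(1+O^*(a^{-2})\big)h_2+O^*(a^{-6})h_1+[\cS]-\varkappa+O^*(a^{-4}).
\end{align*}
The coefficients of these affine functions of $h(t)$ depend on $h$ only through the trajectory $(a,\vt)$. If $[\cM]=0$, then $|[\cS]|\le\frac{11}5\sE+t^{-c}\fm^2$.
\end{prop}

Near each vortex, we rely on the linearized form of the main result in~\cite{GPS}. It is obtained by applying Propositions 6 and 7 there to $V_1+sv$, letting $s\to0$, and using Lemma B.2 there.

\begin{extthm}[\cite{GPS}]\label{t:GPS}
Let $B(v):=\int(|\na v|^2-(1-|V_1|^2)|v|^2+2\ip{V_1,v}^2)$. Any compactly supported $v\in H^1(\R^2)$ can be written as $v=y\cdot\na V_1+i\alpha V_1+v^\perp$, with $|y|+|\alpha|\ls\|v\|_{H^1}$ and
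$$\int|\na(v^\perp\bar V_1)|^2+\ip{x}^{-2}|\na v^\perp|^2+\ip{x}^{-3}|v^\perp|^2+\ip{V_1,v^\perp}^2\ls B(v).$$
\end{extthm}

\begin{prop}\label{p:coer}
If $[\cM]=[\cA]=0$, then
$$(1-o(1))\sE\le X+t^{-c}\fm^2\qquad\text{and}\qquad\|\eps\|^2\ls(\log t)^2\,(X+t^{-c}\fm^2).$$
\end{prop}

The variation of $X$ is described by the next result, which rests on a Morawetz estimate~\cite{Mo} outside the pair. It requires no dispersive information on the linearized flow around $V_1$.

\begin{prop}\label{p:var}
We have $|[\dot\cM]|\ls\fm^2$ and $\int_I|[\dot\cM]|\,dt\la T^\sigma$. If $[\cM]=[\cA]=0$ on $I$, then
$$\int_I\Big|X'+\frac\pi{2a^6}[\cS]+\cT\Big|\,dt\ll\fm^2,\qquad\text{where}\quad\cT:=\int_{r\ge t/16}\T(w):\na^2\phi.$$
\end{prop}

\subsection{Concerning the transparency of the wave}

The term $\cT$ is the main obstacle to a global result. Every band carries an energy of order one, and $\|\na^2\phi\|_\infty$ decays no faster than $1/t$, with a constant which is not small. The direct bound for $\cT$ therefore allows a growth that the accuracy of $U$ cannot compensate. The same critical decay is responsible for the smallness assumption in the construction of planar dispersive solutions by Gustafson, Nakanishi and Tsai~\cite{GNT}. We prove that $\cT$ nevertheless averages out.

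\begin{prop}\label{p:trans}
We have
$$\Big|\int_I\cT\,dt\Big|\le o(1)\int_I\sE\,\frac{dt}t+T^{-c}\fm^2.$$
\end{prop}

The only dangerous contributions come from three-wave resonances. In an inhomogeneous wave, one expects them to be detuned, as in Rosenbluth's analysis~\cite{Ro} of parametric instabilities. At low frequency, however, the dispersion relation is close to that of the KP-I equation, which is degenerate~\cite{ZS}, and the detuning vanishes at leading order. We recover it from the next term in the dispersion relation and from the chirp, that is, from the slow decrease of the frequency of the pair.

\subsection{Concerning the phase of the pair and Theorem~\ref{main}}

As in the construction of multi-solitons~\cite{Me,Ma,MR}, we solve backwards from $T_*$ and pass to the limit. There is one more difficulty here. Backwards in time, the pair has to absorb the wave, and for this it must remain in phase with it over an unbounded number of turns. This is why we do not prescribe the wave. We let an arbitrary admissible trajectory generate it, and we look for a fixed point.

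\begin{proof}[Proof of Theorem~\ref{main}]
Let $h$ be admissible. On the largest interval $[t_1,T_*]\subset[t_0,T_*]$ on which $\|\eps\|\le\fm$, let $\tilde h(t)$ be the unique zero of the two affine functions in Proposition~\ref{p:mod}. We extend it by zero after $T_*$, and set
$$\mathcal N(t):=\sup_{t\le s\le T_*}\max\Big\{\frac{\|\eps(s)\|}{\fm(s)},\ \frac{|\tilde h_1(s)|}{s^{3\sigma}},\ \frac{\int_s^{2s}|\tilde h_1|}{s^{2/3+\sigma'}},\ \frac{|\tilde h_2(s)|}{s^{-2/3+\eta}}\Big\}.$$
The function $\chi(4\mathcal N)\tilde h$, extended by zero to $[t_0,t_1]$, is admissible, since it vanishes when $\mathcal N\ge\frac12$. By the well-posedness of~\eqref{GP}, it depends continuously on $(a,\vt)\in C^0([t_0,T_*])$, and these trajectories form a precompact set. By Schauder's theorem, there is an admissible $h$ such that $h=\chi(4\mathcal N)\tilde h$.

Since $\eps(T_*)=0$, Proposition~\ref{p:mod} gives $\mathcal N(T_*)=o(1)$. Consider the interval on which $\mathcal N\le\frac14$. There we have $h=\tilde h$, so that $[\cM]=[\cA]=0$. Propositions~\ref{p:mod} and~\ref{p:var} give
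$$|h_1|\ls t^{2\sigma},\qquad\int_t^{2t}|h_1|\la t^{\frac23+\sigma},\qquad|h_2|\ls a^{-2}(|\varkappa|+\fm^2).$$
We shall see in~\eqref{kappa} that $|\varkappa|\ls a^{-2}\log t$, so these three bounds improve on~\eqref{adm}. Next, $X(T_*)=0$ and $\frac{11}5\cdot\frac\pi{2a^6}\sim\frac{11}{30t}$. Summing Propositions~\ref{p:var} and~\ref{p:trans} over dyadic intervals, we obtain
$$X(t)\le\frac25\int_t^{T_*}\sE(s)\,\frac{ds}s+Ct^{-c}\fm^2.$$
Since $\frac25<\frac23-2\sigma$, Proposition~\ref{p:coer} and Gronwall's lemma yield $\sE\ll\fm^2$, then $X\ll\fm^2$ and $\|\eps\|\ll\fm$. Hence $\mathcal N=o(1)$, and by continuity the interval is the whole of $[t_0,T_*]$.

We finally let $T_*\to+\infty$. Along a subsequence, the trajectories converge locally uniformly, the functions $U(t)$ converge in $C^\infty_{\rm loc}$, and the solutions converge in $C^0_{\rm loc}([t_0,\infty),L^2_{\rm loc})$ to an even weak solution $\Psi$. By lower semicontinuity, $\Psi$ satisfies $\|\eps\|\le\fm$ for all $t\ge t_0$, and in particular $\Psi_t\in E_2$. The difference $\Psi_t-\Psi_{t_0}$ is locally bounded in $H^1$: the energy bound controls its high frequencies, and the equation controls the low ones. By the uniqueness argument of~\cite{Ka}, $\Psi$ is the solution generated by $\Psi_{t_0}$. The estimates in Theorem~\ref{main} now follow from~\eqref{adm}, from the definition of $U$ with Proposition~\ref{p:wave} and Lemma~\ref{l:nf}, and from~\eqref{log} below.
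\end{proof}

\section{The outgoing wave - Proof of Proposition~\ref{p:wave}}

We first describe the chirp of a band.

\begin{lem}\label{l:chirp}
We have $p_S=S\sum_{|l|\ls1/\omega}c_l\,g_l\,e^{i\Theta_l}$, where $g_l$ is supported in $[\omega/4,4\omega]$, and
$$\Theta_l(\tau):=-\frac4{3\pi\tau^2}+\frac{l\tau}{\omega^2},\qquad|g_l^{(k)}|\ls\omega^{-2k},\qquad\sum|c_l|\ls S^{\sigma'}\log S.$$
\end{lem}

\begin{proof}
The reference frequency $2(3\pi s)^{-1/3}$ equals $\tau$ at $s=\Theta_0'(\tau)$. Insert in~\eqref{wave} a partition of unity $\sum_l\zeta(\omega^2(s-\Theta_l'(\tau)))=1$, with $\zeta\in C_c^\infty$. The term $l$ is bounded by $Ca^2\omega^{-2}\approx S$. On its support, the reference frequency differs from $\tau$ by about $|l|\omega^2$ when $|l|$ is large, and from $2\vt'$ by $O(S^{\sigma'}\omega^2)$. One integration by parts against the reference phase gains $S^{\sigma'}/|l|$. After $e^{i\Theta_l}$ has been factored out, a derivative in $\tau$ produces $\omega^{-2}$ times an integral of the same type, because $|\Theta_l''|\approx\omega^{-4}$.
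\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:wave}]
The function $e^{-i\varrho}\mathsf h(\varrho)$ is a symbol of order $3/2$. Hence $\phi^S$ is the convolution in time of $\chi^Sa^2e^{-2i\vt}$ with a kernel that decays rapidly away from the window $|t-s-r/\sqrt2|\ls\omega^{-1}+r\omega^2$. This gives the localization in $(iii)$.

Assume that $S\ge t^{1-30\sigma}$. By~\eqref{adm}, the signal differs from a pure tone on this window by a relative error $O^*(a^{-2})(1+r\omega^3)$, and the $L^1$ norm of the kernel is at most $(1+r\omega^3)^C$ times the supremum of its Fourier transform. It follows that
\begin{equation}\label{young}
|\phi^S|\la\omega^{1/2}r^{-1/2}\qquad\text{for }r\ge R/4,
\end{equation}
and each derivative in $t$ or $x$ gains $O^*(\omega)$. This proves $(ii)$. For $r\approx R$, we compare with the pure tone at time $t$ and sum over $S$, which gives $(i)$.

For any band and for $r\omega\ge1$, we use Lemma~\ref{l:chirp}. The phase $k(\tau)r-\tau t+\Theta_l(\tau)$ has a second derivative comparable to $-(r\omega+\omega^{-4})$, and the amplitude is smooth at the scale $\omega^2\ge(r\omega+\omega^{-4})^{-1/2}$. The stationary phase bound and Plancherel's theorem in $r$ give
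\begin{equation}\label{band}
|\phi^S|\ls\frac{S^{\sigma'}\log S\ \omega^{1/2}}{r^{1/2}(1+r\omega^5)^{1/2}},\qquad\|\phi^S\|_{L^2(r\omega\ge1)}\ls\omega^{-1},
\end{equation}
with a gain $\omega$ for $\nu^S$ and for each derivative. The three uniform norms in $(iii)$ are largest for $\omega\approx t^{-1/5}$, where $S^{\sigma'}=t^{0.66\sigma}$. The other bounds follow by interpolation. For the $L^4$ and $L^5$ norms, we use~\eqref{young} when $S\ge t^{1-30\sigma}$ and~\eqref{band} otherwise.
\end{proof}

Let $r^{-1/2}f(t,r,\theta)$ be obtained from $\phi_1$ by keeping the leading term of $\mathsf h$ at infinity. For each $\theta$, $f$ is a superposition of the waves $e^{i(kr-\Omega(k)t)}$, with $|k|$ small. A \emph{radial source} is an expression $r^{-1}\p_rB(\p_rf,\p_rf)$, where $B$ is a real bilinear Fourier multiplier in $r$ with smooth symbol. By Proposition~\ref{p:wave}, the right-hand sides of~\eqref{W2} are radial sources (times $e_r$ for the first one), up to $O(t^{-4/3})$ in $H^k(r\ge t/100)$. For the term $\nu_1\Delta\phi_1=-\frac14\p_t\nu_1^2$, we use that $\Omega(k_1)+\Omega(k_2)$ is divisible by $k_1+k_2$.

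\begin{lem}\label{l:nf}
Given two radial sources $Q_1$ and $Q_2$, there exists $(\nu_2,\phi_2)$ such that
$$\p_t\nu_2+2\Delta\phi_2=Q_1,\qquad\na(\p_t\phi_2+L\nu_2)=Q_2\,e_r,$$
up to $O^*(t^{-4/3})$ in $H^k(r\ge t/50)$. In this region, $W_2:=(\nu_2,\na\phi_2)$ and its derivatives satisfy
$$\|W_2\|_2\la t^{-\frac13},\qquad\|W_2\|_\infty\ls t^{-\frac76},\qquad\big\||\na W_1||W_2|+|W_1||\na W_2|\big\|_2\la t^{-\frac43}.$$
Moreover, $\|\phi_2\|_\infty\la t^{-1/3}$, and $(\nu_2,\phi_2)$ is negligible for $r\ge2t$.
\end{lem}

\begin{proof}
We solve the one-dimensional system $\p_t\tilde\nu+2\p_rv=rQ_1$, $\p_tv+\p_r(1-\frac12\p_r^2)\tilde\nu=rQ_2$ for each pair of frequencies. Its determinant is
$$\big(\Omega(k_1)+\Omega(k_2)\big)^2-\Omega(k_1+k_2)^2=k_1k_2(k_1+k_2)^2\,e(k_1,k_2),$$
with $e$ smooth and $e(0,0)\ne0$. The entries of its matrix are divisible by $k_1+k_2$, and the symbols of the sources by $k_1k_2(k_1+k_2)$. Therefore $\tilde\nu=B_1(f,f)$ and $v=B_2(f,f)$ for smooth symbols, and these operators obey H\"older's inequality. We take $\nu_2=\tilde\nu/r$ and $\phi_2=-r^{-1}\int_r^\infty v$. The errors in the two-dimensional system are $O(t^{-1}\|\phi_1\|_4^2)$, and all the bounds follow from Proposition~\ref{p:wave} $(iii)$ and~\eqref{band}. In particular, $\||\na W_1||W_2|\|_2\ls\|\na W_1\|_{10}\|\phi_1\|_5^2$.
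\end{proof}

To obtain~\eqref{W2}, we absorb $L^{-1}$ in the symbol and multiply $(\nu_2,\phi_2)$ by $1-\chi_{t/16}$. This cut-off costs $O^*(t^{-4/3})$, because the sources themselves have this size for $t/16\le r\le t/2$.

\section{Estimates for the approximate solution and the remainder}

Write $\cG=\cE-\cP_{b,\mu}$ and $g:=\p_tU-K_{b,\mu}U$. In polar form, we have
$$\cG'(U)=U\Big(\fb-\frac{i\fc}{\rho^2}\Big),\qquad g=U\Big(\frac{g_n}{2\rho^2}+ig_\phi\Big),$$
where
\begin{align*}
\fb&=|\na\Phi|^2-\Delta\rho/\rho+n(U)-2b\cdot\na\Phi-\mu,&\fc&=\dv(\rho^2(\na\Phi-b)),\\
g_\phi&=\p_t\Phi+2b\cdot\na\Phi+\mu,&g_n&=\p_t\rho^2+2\dv(\rho^2b).
\end{align*}
The error of $U$ in~\eqref{GP} is $ig-\cG'(U)$. Its errors in the equations for the mass and for the phase are $r_n:=2\fc+g_n$ and $r_\phi:=\fb+g_\phi$. Its error in the second equation of~\eqref{light} is $\rho^2\na r_\phi+r_n\na\Phi$. We set $|W|:=(|\nu|+|\na\nu|+|\na\phi|)1_{r\ge R}$.

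\begin{lem}\label{l:res}
$(i)$ For $r\le R/2$, we have $|\cG'(U)|\ls a^{-2}\ip d^{-2}$ and $g=h_2\p_\vt U+a'\p_aU$, with $|\p_\vt U|+a|\p_aU|\ls a^2\ip d^{-1}(a+r)^{-1}$.

$(ii)$ For $R/4\le r\le2R$, we have $|\fb|+|g_\phi|\la a^{-6}$ and $|\fc|+|g_n|\la a^{-8}$.

$(iii)$ For $r\ge2R$, we have $|\fb|\ls|W|^2+r^{-2}|W|$ and $|\fc|\ls r^{-2}|W|$, up to derivatives of $W$. Moreover, $\int_{r\ge2R}(|\fb g_n|+|\fc g_\phi|)\la a^{-10}$ and $\|(r_n,\na r_\phi)\|_{L^2(r\ge2R)}\ls a^{-4}$.

$(iv)$ For $4a\le r\le t/16$, we have $|r_n|+|\na r_\phi|+|r_\phi|/r\la r^{-4}+t^{-1/2}r^{-5/2}+t^{-4/3}r^{-1}$.
\end{lem}

\begin{proof}
Let $\vt=0$, $\theta_\pm:=\arg(x\mp a)$ and $\Phi_0:=\theta_++\theta_-$. For $r\le R/2$,
$$\fb=|\na\Phi|^2-\Delta\rho/\rho+n(U)-a^{-2}(\p_\theta\Phi-2),\qquad\fc/\rho^2=\Delta\Phi+\na\log\rho\cdot(2\na\Phi-a^{-2}x^\perp).$$
In $\fb$, the terms involving only one vortex cancel by the equation for $V_1$. The interaction terms of size $(a+r)^{-2}$ cancel up to $O(a^{-2}\ip d^{-2})$, because
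$$\fn=a^{-2}(\p_\theta\Phi_0-2)-2\na\theta_+\cdot\na\theta_-.$$
The derivatives of order $l$ of $|V_+V_-|^2\fn$ are $O((a+r)^{-2}\ip d^{-l})$, and those of $\Phi-\Phi_0$ are $O(a^{-2}(a+r)^{-l})$. This bounds the other terms of $\fb$. For $\fc$, we also use the point-vortex law, in the form $2\na\theta_\mp-a^{-2}x^\perp=O(a^{-2}d)$ near $\pm a$. This proves $(i)$. For $4a\le r\le2R$, the density and the phase of $U^\flat$ are
$$1-4r^{-2}+\nu_*+O(a^2r^{-4})\qquad\text{and}\qquad2\theta+\phi_*+O(a^4r^{-4}),$$
the last error being harmonic. Since $2\Delta\phi_*=a^{-2}\p_\theta\nu_*$, we get $|\fc|+|\na\fb|\ls r^{-4}$ for $U^\flat$. Combined with Proposition~\ref{p:wave} $(i)$ and~\eqref{adm}, this proves $(ii)$ and $(iv)$ for $r\le R$.

For $r\ge R$, we have
\begin{equation}\label{resfar}
\begin{split}
r_n&=\p_t\nu+2\Delta\phi+4r^{-2}\p_\theta\nu+2\dv(n(U)\na\phi),\\
r_\phi&=\p_t\phi+L\nu+4r^{-2}\p_\theta\phi+|\na\phi|^2-\big(\Delta\rho/\rho-\Delta\rho_2/\rho_2-\tfrac12\Delta\nu\big).
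\end{split}
\end{equation}
The linear parts vanish for $r\le t/16$, whence $(iv)$. For $R\le r\le2R$, we have $g_\phi=\chi_R(\p_t+a^{-2}\p_\theta)\phi+O^*(a^{-6})$ and $g_n=\chi_R(\p_t+a^{-2}\p_\theta)\nu+O^*(a^{-8})$, whence $(ii)$. For $r\ge2R$, we find $\fc=2r^{-2}\p_\theta\nu$, and $-\fb$ is the sum of $|\na\phi|^2$ and of the last bracket in~\eqref{resfar}. Statement $(iii)$ then follows from Proposition~\ref{p:wave} and Lemma~\ref{l:nf}. For instance, on $r\ge t/16$ we have $\|\fb\|_2\ls t^{-4/5+2\sigma}$ and $\|g_n\|_2\ls t^{-1+\sigma}$.
\end{proof}

We now turn to the remainder. The means of $w$ on unit balls vary at most logarithmically, so that
\begin{equation}\label{log}
\|w-1\|_{H^1(B(y,1))}\ls\fm\log(t+|y|).
\end{equation}
Any function $w$ of small energy has an approximate phase. If $w_1$ is its mollification at scale one, then $\psi:=\arg w_1+\ip{iw_1,w}$ satisfies
\begin{equation}\label{psi}
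j(w)=\na\psi+q_0,\qquad\|\na\psi\|_2^2+\|q_0\|_1\ls\int\eGL(w).
\end{equation}
Indeed, $q_0=(|w_1|^2-1)\na\arg w_1+\ip{i(w-w_1),\na(w+w_1)}$. For $d\ge2$, and with $N:=n(w)$ and $J:=j(w)$, we have $[n]=\rho^2N$, $[j]=\rho^2J+[n]\na\Phi$ and
\begin{equation}\label{dT}
\begin{split}
[\T]={}&\rho^2\big(2\ip{\na w\otimes\na w}+4\na\Phi\odot J+2\na\log\rho\odot\na N\big)\\
&+2N\ip{\na U\otimes\na U}+\big(n(U)[n]+\tfrac12[n]^2\big){\rm Id},
\end{split}
\end{equation}
where $\odot$ is the symmetrized tensor product. In the whole plane, this gives
\begin{equation}\label{dj}
\begin{gathered}
{}[j]=\na\psi+(1-\chi(d))[n]\na\Phi+q,\qquad|q|\ls(\ip d^{-2}+|W|)\fe^{1/2}+\fe+|q_0|,\\
|[\T]|\ls(\ip d^{-1}+|W|)\fe^{1/2}+\fe.
\end{gathered}
\end{equation}

System~\eqref{light} is diagonalized by $Z(u):=(L/2)^{1/2}n-i|\na|^{-1}\dv j$, which solves
\begin{equation}\label{Z}
(\p_t+iH)Z(u)=\mathcal D\,\T(u),\qquad\mathcal D:=i|\na|^{-1}\dv\dv.
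\end{equation}
We set $z:=[Z]$. We shall use the two linear estimates
\begin{gather}
\int_\R\|e^{-isH}v\|_{L^2(r\le\varrho)}^2\,ds\ls\varrho\|v\|_2^2,\label{kato}\\
\Big\|\int_{I'}e^{isH}P_kv(s)\,ds\Big\|_2^2\ls|I'|\log(2+k^2|I'|)\,\|v\|_{L^\infty L^1}^2,\label{disp}
\end{gather}
for any interval $I'$. The first is the local smoothing estimate~\cite{KPV}, since $\Omega'\ge\sqrt2$. The second follows by expanding the square and using $\|e^{itH}P_k\|_{L^1\to L^\infty}\ls\min(k^2,|t|^{-1})$, see~\cite[Section 1.2]{GNT}.

\section{Modulation parameters - Proof of Proposition~\ref{p:mod}}\label{s:mod}

We give the definitions for $\vt=0$. All the fields are then rotated with the pair. Set $\tilde\chi:=\chi_{R/4}$. For such fields $(b,\mu)$, supported in $r\le R/2$, formula~\eqref{Pdot} and the invariance by rotation give
\begin{equation}\label{Sdef}
\begin{split}
\cS_{b,\mu}(u)&:=\int\T:\na b+\int j\cdot(\na\mu+a^{-2}\p_\vt b)+\int n\big(L\dv b+\tfrac12a^{-2}\p_\vt\mu\big)\\
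&=-\ip{\cG'(u),K_{b,\mu}u}.
\end{split}
\end{equation}

\noindent\textbf{Step 1. The strain field.} Let $b_0=\na^\perp\zeta$, where $\zeta$ is obtained from $-x_1x_2/2$ by means of cut-off functions at scale $a$. They make $\zeta$ equal to its affine Taylor polynomial near $\pm a$, and to $0$ for $r\ge Ca$. We take them radial about $\pm a$ and $0$, and varying slowly in the logarithm of the radius. Then $b_0=\pm\frac a2e_1$ near $\pm a$, and $|\na b_0|\le\frac{11}{20}$ in operator norm. The function
$$\mu_0:=-\tilde\chi\,(a\p_a\Phi_0+2b_0\cdot\na\Phi_0)$$
is smooth, with $|\na^l\mu_0|\ls a^2(a+r)^{-2-l}$, and by construction
\begin{equation}\label{KD}
|K_{b_0,\mu_0}U-\tilde\chi\,a\p_aU|\ls a^{-2}.
\end{equation}
Integrations by parts give $2\int\na\Phi_0\otimes\na\Phi_0:\na b_0=2\pi$ and $\int\na\Phi_0\cdot\p_\vt b_0=-2\pi a^2$. Replacing $\na\Phi_0$ by $j(U)$ in the second integral costs $O(\log t)$, since $n(V_\pm)\na\theta_\pm$ has zero mean on circles about $\pm a$. Hence $\cS_{b_0,0}(U)=O(a^{-2}\log t)$. By Lemma~\ref{l:res} $(i)$ and~\eqref{KD}, it follows that
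\begin{equation}\label{kappa}
\varkappa:=\ip{\cG'(U),\tilde\chi\,a\p_aU}=O(a^{-2}\log t),\qquad\cS_{b_0,\mu_0}(U)=-\varkappa+O^*(a^{-4}).
\end{equation}

\noindent\textbf{Step 2. Removing the linear term.} Since $d\approx a$ on the support of $\na b_0$, formula~\eqref{dT} gives
$$[\cS_{b_0,\mu_0}]=2\int\ip{\na w\otimes\na w}:\na b_0+\int[j]\cdot G+\int[n]\fh_0+O^*(a^{-2}\fm),$$
where $\fh_0:=\frac12a^{-2}\p_\vt\mu_0-2\na\Phi_0\otimes\na\Phi_0:\na b_0$ and
$$G:=a^{-2}\p_\vt b_0-\na(a\p_a\Phi_0+2b_0\cdot\na\Phi_0)+2(\na b_0+\na b_0^T)\na\Phi_0.$$
The field $G$ is smooth at scale $a$, of size $a^2(a+r)^{-3}$. It is divergence free, because $\dv b_0=0$ and $\Phi_0$ is harmonic. By scaling and reflection, $G=c_0a^{-2}x^\perp$ at $\pm a$, for an absolute constant $c_0$. The field $\tilde G:=G-c_0a^{-2}\chi_Rx^\perp$ is thus divergence free and $O(a^{-2}d)$. If $[\cM]=0$, then
$$\int[j]\cdot G=\int[j]\cdot\tilde G+2c_0a^{-2}\int\chi_R[n].$$
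We insert~\eqref{dj}. The gradient drops out, and $q$ contributes $O^*(a^{-2}\fm)+O(a^{-2}R\fm^2)\ll\fm^2$. We are left with $\int[n]\fh+O^*(a^{-2}\fm)$, where
$$\fh:=\tilde\chi\big(\fh_0+(1-\chi(d))\tilde G\cdot\na\Phi_0+2c_0a^{-2}\big),\qquad|\fh|+\ip d|\na\fh|\ls(a+r)^{-2}.$$

We set $b_1:=-\tilde\chi\na\Delta^{-1}\fh$, so that $|b_1|+(a+r)|\na b_1|\la(a+r)^{-1}$, and we define
$$\cA:=\cP_{b_0+b_1,\mu_0},\qquad\cS:=\cS_{b_0+b_1,\mu_0}.$$
By~\eqref{dj} and~\eqref{Sdef}, $[\cS_{b_1,0}]=-\int[n]\fh+O^*(a^{-2}\fm)$. This proves the bound for $[\cS]$.

By reflection, $b_1(\pm a)$ is parallel to $e_1$. Hence $b_1=c_1b_0+O^*(a^{-2}d)$, with $c_1=O^*(a^{-2})$. Step 1 and Lemma~\ref{l:res} $(i)$ then give $\cS_{b_1,0}(U)=O^*(a^{-4})$, so that $\cS(U)=-\varkappa+O^*(a^{-4})$.

\medskip\noindent\textbf{Step 3. The two derivatives.} Since $\cA(U)$ does not depend on $\vt$,
$$[\cA]'=\cS(u)+h_2\,\p_\vt\cA(u)+a'[\p_a\cA]+R'[\p_R\cA]-a'\ip{iK_{b_0+b_1,\mu_0}U,\p_aU}.$$
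By~\eqref{dj}, the quantities $[\p_\vt\cA]$, $a[\p_a\cA]$ and $R[\p_R\cA]$ are $O^*(a\fm)$. By~\eqref{KD}, the last bracket is $O^*(a^{-1})$. By Step 1, $\p_\vt\cA(U)=-2\pi a^2+O^*(1)$. This is the second formula in Proposition~\ref{p:mod}.

For the first one,~\eqref{Pdot} reads
\begin{equation}\label{Mdot}
\dot\cM(u)=\int\chi_R'\ip{\p_ru,(\p_\theta-2i)u}+\int\p_t\chi_R\,\big(\tfrac12x^\perp\cdot j-n\big).
\end{equation}
The Wronskian of the Bessel functions gives $r\int_0^{2\pi}\p_r\phi_*\,\p_\theta\phi_*\,d\theta=\frac{\pi^2}4a^4k(2a^{-2})^4$. Since $k(2a^{-2})=\sqrt2a^{-2}+O(a^{-6})$, we obtain
\begin{equation}\label{flux}
\int\chi_R'\ip{\p_rU,(\p_\theta-2i)U}=-\pi^2a^{-4}+O^*(a^{-6}),
\end{equation}
and the same holds with $\tilde\chi$ in place of $\chi_R$. On the other hand, $\ip{\cM'(U),(\p_\theta-2i)U}=0$, so that
$$\ip{\cM'(U),\p_tU}=a'\ip{\cM'(U),\tilde\chi\p_aU}+O^*(a^{-6})+O^*(a^{-8})h_1+O^*(a^{-2})h_2.$$
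By~\eqref{KD} and the invariance by rotation, $\ip{\cM'(U),\tilde\chi a\p_aU}=\p_\vt\cP_{b_0,\mu_0}(U)+O^*(1)=-2\pi a^2+O^*(1)$. It remains to observe that $2\pi aa'=\pi^2a^{-4}+\frac\pi3a^{-4}h_1$. \qed

\section{Coercivity - Proof of Proposition~\ref{p:coer}}

Let $e_1$ be the energy of $w$ on $a^{1/8}\le d\le2a^{1/4}$. We choose $\ell\in[a^{1/8},a^{1/4}]$ such that its energy $e_0$ on $\ell\le d\le2\ell$ is $O(e_1/\log t)$. We choose $\alpha$ such that the mean of $w$ on these two annuli is positive, which increases $\int\fe$ at most by a logarithmic factor. We then split $\eps=\eps_{\rm in}+\eps_{\rm out}$, with $\eps_{\rm in}:=\chi(d/\ell)\eps$. The linear part of $\cG(U+\eps)-\cG(U)$ is additive, and by Poincar\'e's inequality the other terms are additive up to $O(e_0)$.

We first consider $w_{\rm out}:=1+\eps_{\rm out}/U$, and denote its energy by $E_{\rm out}\ge\sE$. The decoupling identity of Lassoued and Mironescu~\cite{LM} takes the form
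\begin{align*}
\cG(Uw_{\rm out})-\cG(U)=\int\Big(&\tfrac12\rho^2|\na w_{\rm out}|^2+\tfrac14\rho^4n(w_{\rm out})^2\\
&+\rho^2(\na\Phi-b)\cdot j(w_{\rm out})+\tfrac12\rho^2\fb\,n(w_{\rm out})\Big).
\end{align*}
We apply~\eqref{psi} to $w_{\rm out}$. The contribution of $q_0$ is $\ll\fm^2$, since $|\na\Phi-b|\ls\ell^{-1}+a^{-2}R\ll1$ on its support. The contribution of $\psi$ is $-\int\fc\psi$. This term and the one with $\fb$ are $O^*(a^{-2}\fm)$ by Lemma~\ref{l:res}, because $\psi$ vanishes near the vortices and grows logarithmically. Hence the left-hand side is $E_{\rm out}+O(t^{-c}\fm^2)$.

Near the point $a$, we write $\eps_{\rm in}=e^{i\theta_-}v(\cdot-a)$, so that $\|v\|_{H^1}\la a^{1/4}\fm$. A Taylor expansion and Lemma~\ref{l:res} $(i)$ give $\cG(U+\eps_{\rm in})-\cG(U)=B(v)+O(t^{-c}\fm^2)$, each vortex contributing one half. We decompose $v$ according to Theorem~\ref{t:GPS}. The modes $y\cdot\na V_1$ and $i\alpha V_1$ contribute $O(a^{-1/4}|y|^2+t^{-c}\fm^2)$ to $e_1$, and $|y|\la\fm+B(v)^{1/2}$ by restriction to the unit ball. Therefore $e_1\ls E_{\rm out}+B(v)+e_0+t^{-c}\fm^2$, and $e_0$ can be absorbed:
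\begin{equation}\label{co}
(1-o(1))\big(E_{\rm out}+B(v)\big)\le X+t^{-c}\fm^2.
\end{equation}
This is the first inequality.

It remains to estimate $y$. We split $[\cM]$ and $[\cA]$ in the same way. By~\eqref{psi}, the outer parts are $O(a\log t\,E_{\rm out}^{1/2}+R\fm^2)$. At the point $a$, the two vector fields are $\frac a2e_2$ and $\frac a2e_1+O(1)$. Up to $O^*(a^{1/2}\fm)$, the inner parts are therefore the two components of $-2a\int\ip{i\na V_1,v}$. On $B(0,2\ell)$, we have $\int\ip{i\p_1V_1,\p_2V_1}=\pi+o(1)$, $\int\ip{i\na V_1,iV_1}=0$ and $|\int\ip{i\na V_1,v^\perp}|\ls\log t\,B(v)^{1/2}$. The two constraints thus give
$$|y|^2\ls(\log t)^2\big(E_{\rm out}+B(v)\big)+t^{-c}\fm^2.$$
After a phase shift which removes the mode $iV_1$, we have $\|\eps\|^2\ls E_{\rm out}+B(v)+|y|^2+t^{-c}\fm^2$, and we conclude by~\eqref{co}. \qed

\section{Local energy decay}

The low-frequency radial part of $w$ carries no angular momentum, and we do not try to control it. The rest of $w$ leaves the wave zone.

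\begin{lem}\label{l:led}
Let $\beta:=\eta^2$. For $t\in I$ outside a set of measure $T^{-100}$, we can write $w=w_0w'$ on $R\le r\le T/20$, where $w_0$ is radial, has energy $O^*(\fm^2)$, and satisfies $|n(w_0)|+|\na w_0|\ls\fm$. Moreover, $Y_\varrho^2:=\int_{\varrho\le r\le2\varrho}\eGL(w')$ satisfies
$$\int_IY_\varrho^2\,dt\ls\varrho\,T^{2\beta}\fm^2\qquad\text{for }R\le\varrho\le T/40.$$
\end{lem}

\begin{proof}
Let $r_1:=100\,T^{1/6}$. We choose $\alpha(t)$ such that a smooth average of $w$ over $r\approx T$ is positive. Then~\eqref{log} still holds, and $|\alpha'|\ls T^{-1}$.

\medskip\noindent\textbf{Step 1. Good times.} The function $Du:=\na u-2i(1-\chi_1)u\na\theta$ is $O(T^C)$ in $L^\infty L^2$, and $(i\p_t+\Delta)Du$ is $O(T^C)$ in $L^\infty(L^2+L^{4/3})$. By the Strichartz estimates, $\|Du\|_{L^4(I\times\R^2)}\ls T^C$. Given a large constant $A$, we thus have $\|Du(t)\|_4\le T^{C+A}$ outside a set of times of measure $O(T^{-A})$. At these \emph{good} times,~\eqref{log} and the logarithmic Sobolev inequality~\cite{BW} give $|w-1|\ls T^\beta\fm$ for $r\le T$. The variables $N$ and $\varphi:=\arg w$ then solve, for $r\ge4a$ and with $v:=2\na\Phi$,
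\begin{equation}\label{polar}
\begin{split}
\p_tN+2\dv((1+N)\na\varphi)&=-v\cdot\na N-(1+N)(4\na\log\rho\cdot\na\varphi+r_n/\rho^2),\\
\p_t\varphi+|\na\varphi|^2-\frac{\Delta|w|}{|w|}+N&=-v\cdot\na\varphi+2\na\log\rho\cdot\na\log|w|-n(U)N-r_\phi-\alpha'.
\end{split}
\end{equation}

\noindent\textbf{Step 2. The phase near the pair.} We claim that, with $\bar\varphi$ the angular mean and the time integral restricted to good times,
\begin{equation}\label{near}
\int_I\int_{r\approx r_1}\frac{|\varphi-\bar\varphi|^2}{r_1^2}\ls T^{1-\sqrt\eta}\,\fm^2.
\end{equation}
Let $k:=T^{\sqrt\eta}/r_1$. We can replace $\varphi$ by the phase $\psi$ in~\eqref{psi}, the error being quadratic. The frequencies of $\psi$ above $k$ contribute $O(T^{1-2\sqrt\eta}\fm^2)$. By~\eqref{dj}, $\na P_{\le k}\psi$ is a Riesz transform of $\Im P_{\le k}z$, up to $O^*(k\fm)$ in $L^2$. By~\eqref{Z},~\eqref{dj} and Lemma~\ref{l:res},
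$$\|(\p_t+iH)P_{\le k}z\|_2\la k^2\fm+ka^{-2}.$$
Here we have used that the error of $U$ is $O^*(a^{-2})$ in $L^1(r\le2R)$. On intervals of length $r_1T^{2\sqrt\eta}$, $P_{\le k}z$ is therefore a free wave up to $O(T^{C\sqrt\eta}a^{-2})$. Applying~\eqref{kato} on each of them proves~\eqref{near}.

\medskip\noindent\textbf{Step 3. The radial part.} Let $k_r:=T^{-1/8}$. Let $\Pi$ denote the multiplication by a cut-off function supported in $r_1/4\le r\le T/16$ and equal to $1$ on $r_1/2\le r\le T/17$, followed by the angular mean and by $P_{\le k_r}$. We set $(N_0,\varphi_0):=\Pi(N,\varphi)$ and $w_0:=(1+N_0)^{1/2}e^{i\varphi_0}$. Then $w'$ solves~\eqref{polar} with the background $Uw_0$, and without $\alpha'$. We denote the new coefficients by $v'$, $\rho'$, $r_n'$ and $r_\phi'$.

At radius $r$, the operator $\Pi$ maps $L^1$ to $L^2$, and $L^2$ to $L^\infty$, with norm $O((k_r/r)^{1/2})$. This gives the bounds for $w_0$, and
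\begin{equation}\label{bg}
|v'|+|\rho'-1|+r(|\na v'|+|\na\rho'|)\ls T^{-1/50}.
\end{equation}
The new residuals are obtained by applying $\Pi$ to the terms of~\eqref{polar} which are not in~\eqref{lin}, and subtracting the same terms evaluated at $(N_0,\varphi_0)$. The part $4\na\theta$ of $v$ contributes to neither, and $|v-4\na\theta|\la a^2r^{-3}+(Tr)^{-1/2}$. By Lemma~\ref{l:res} $(iv)$, the $L^2$ norm of $(r_n',\na r_\phi',r_\phi'/r)$ on the dyadic annulus of radius $r$ is
\begin{equation}\label{newres}
\mathcal R_r\la r^{-3}+T^{-\frac12}r^{-\frac32}+T^{-\frac43}+k_r^{\frac32}r^{-\frac12}\fm^2+k_r\big(a^2r^{-3}+(Tr)^{-\frac12}\big)\fm.
\end{equation}
In the rest of the proof, $(N,\varphi)$ denotes the polar variables of $w'$. Up to negligible terms, the radial part of $\varphi$ now has frequencies at least $k_r$.

\medskip\noindent\textbf{Step 4. The Morawetz identity.} Let $\kappa(\log r)$ decrease from $4-\beta$ to $-1+\beta$ on an interval which ends at $r=R$. We take its length fixed, and so large that the derivatives of $\kappa$ are smaller than $\beta^3$. Define $\fp_0$ by $r\fp_0'=\kappa\fp_0$ and $\fp_0(R)=1/R$. Let $\fp$ be the product of $\fp_0$ with a cut-off function which increases from $0$ to $1$ on $[r_1,2r_1]$ and returns to $0$ on $[T/20,T/18]$. We set $\Xi:=\fp x$, $\ell:=\dv\Xi-\beta\fp$ and
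$$M:=\int N\,\Xi\cdot\na\varphi+\frac12\int\ell N\varphi,\qquad\text{so that}\quad|M|\ls T^{2\beta}\fm^2.$$
To define $M$ at all times, we write $N\na\varphi=j(w')-\na\varphi$, and we replace $\arg$, here and in Step 3, by a smooth compactly supported function equal to it near $1$. Then $|M'|\ls T^C$, and the bad times can be ignored if $A$ is large enough.

For solutions to~\eqref{lin}, we compute
\begin{equation}\label{mor}
\begin{split}
M'=\int\Big(&\na\Xi:\big(2\na\varphi\otimes\na\varphi+\tfrac12\na N\otimes\na N\big)+\beta\fp\big(\tfrac12N^2+\tfrac14|\na N|^2-|\na\varphi|^2\big)\\
&-\tfrac12\varphi^2\Delta\ell+\tfrac18N^2\Delta(\ell-2\dv\Xi)\Big).
\end{split}
\end{equation}
For $r\le T/20$, the first line is bounded below by $c\beta\fp(|\na\varphi|^2+N^2+|\na N|^2)$. Where $\fp=\fp_0$, it absorbs the term in $N^2$, as well as the radial part of $\varphi^2\Delta\ell$, since $rk_r\ge T^{1/24}$. The other angular modes satisfy $|m|\ge2$, because $w'$ is even. In the variable $s=\log r$, their contribution is
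$$\int\fp\Big((2+2\kappa-\beta)|\p_s\varphi|^2+(2-\beta)m^2|\varphi|^2-\tfrac12(\kappa+2-\beta)\kappa^2|\varphi|^2+O(\beta^3)|\varphi|^2\Big)ds.$$
Hardy's inequality allows us to replace $|\p_s\varphi|^2$ by $\frac14\kappa^2|\varphi|^2$, with errors of the same type. The resulting coefficient is $(2-\beta)(m^2-\frac14\kappa^2)\ge\beta$. Hence~\eqref{mor} controls $\int\fp\,\eGL(w')$, up to terms on the two cut-off annuli.

For~\eqref{polar} with vanishing right-hand side, the exact identities are
\begin{align*}
\p_t(N\na\varphi)&=-2\dv\ip{\na w'\otimes\na w'}-\na\big(\tfrac12N^2-|\na\varphi|^2+|\na\log|w'||^2+\Delta(\log|w'|-\tfrac12N)\big),\\
\tfrac12\p_t\int\ell N\varphi&=\int(1+N)\na\varphi\cdot\na(\ell\varphi)+\tfrac12\ell N\big(\Delta|w'|/|w'|-N-|\na\varphi|^2\big).
\end{align*}
They differ from~\eqref{mor} by terms of relative size $\|N\|_\infty\ll1$. The transport terms contribute
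$$\int(\Xi\wedge v')(\na N\wedge\na\varphi)+N\dv\Xi\ v'\cdot\na\varphi+\tfrac12N\varphi\dv(\ell v').$$
After one integration by parts in the first term, they have relative size $T^{-1/50}$ by~\eqref{bg}. So do the terms involving $\rho'$, if we integrate $N\,\Xi\cdot\na((\rho'^2-1)N)$ by parts. By the Cauchy-Schwarz inequality and~\eqref{newres}, the residuals cost $T\sum_{r\text{ dyadic}}r^2\fp_0\mathcal R_r^2\ll\fm^2$ after integration in time.

Finally, the outer annulus costs $O(T^{2\beta}\fm^2)$. On the inner one, the first line of~\eqref{mor} is non-negative. Since $T\fp_0(r_1)\la1$, the other terms there are $\ll\fm^2$ by~\eqref{near} and~\eqref{bg}. Integration over $I$ completes the proof.
\end{proof}

\section{Variation of the energy - Proof of Proposition~\ref{p:var}}

The energy of $u$ is conserved. Since $-i\cE'(U)=-i\cG'(U)+K_{b,\mu}U$ and $[\cM]=0$, we have
\begin{equation}\label{Xdot}
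X'=-a^{-2}[\dot\cM]-[\dot\cW]-\ip{\cG'(U),g}.
\end{equation}

\noindent\textbf{The last term.} By Lemma~\ref{l:res}, it equals $h_2\ip{\cG'(U),\tilde\chi\p_\vt U}+\varkappa a'/a+O^*(a^{-10})$. The first bracket is minus the flux in~\eqref{flux} for $\tilde\chi$, that is, $\pi^2a^{-4}+O^*(a^{-6})$. We have $a'/a=\frac\pi2a^{-6}+\frac16a^{-6}h_1$, and we take $h_2$ from the equation $[\cA]'=0$. The leading terms in $\varkappa$ cancel, and
$$\ip{\cG'(U),g}=\frac\pi{2a^6}[\cS]+\frac{\varkappa h_1}{6a^6}+O^*(a^{-10}).$$
By~\eqref{adm}, the integral of the last two terms over $I$ is $O^*(T^{-2/3+\sigma'})\ll\fm^2$.

\medskip\noindent\textbf{The zone $R\le r\le2R$.} Here $\phi=O^*(a^{-2})$ and $\nu=O^*(a^{-4})$. In~\eqref{Mdot}, the term containing $\p_t\chi_R$ contributes $O(R\fm^2/t)+O^*(\fm/t)$ to $[\dot\cM]$, by~\eqref{psi}. The other one contributes
\begin{equation}\label{dM}
\int\chi_R'\big(\p_r\phi\ x^\perp\cdot J+\p_\theta\phi\ e_r\cdot J\big)+\int\chi_R'\rho^2\ip{\p_rw,\p_\theta w},
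\end{equation}
plus terms which are linear in $(N,\na N,J)$, with coefficients $O^*(a^{-4})$ in $L^2$. In particular, $|[\dot\cM]|\ls\fm^2$.

We now use $w=w_0w'$. The coefficients which are linear in the wave have zero angular mean in the polar frame, so they only see $w'$. Those which are quadratic in the wave are smaller by a factor $O^*(a^{-2})$. In the last integral of~\eqref{dM}, the terms which are linear in $w'$ are derivatives in $\theta$, apart from the factor $\nu$ in $\rho^2$. Hence
$$|[\dot\cM]|\ls Y_R^2+O^*(a^{-2}Y_R+\fm/t)+R\fm^2/t,$$
and Lemma~\ref{l:led} gives $\int_I|[\dot\cM]|\la T^\sigma$.

In this zone, Proposition~\ref{p:wave} $(i)$ also gives $\na b_W=O^*(a^{-6})$, $L\dv b_W+\frac12\p_t\mu_W=O^*(a^{-8})$ and
$$\p_tb_W+\na\mu_W=-a^{-2}\chi_R'\big(\p_r\phi\ x^\perp+\p_\theta\phi\ e_r\big)+O^*(a^{-8}).$$
Thus $[\dot\cW]$ cancels the first integral of~\eqref{dM} in~\eqref{Xdot}. By the same argument as above, what remains is bounded by
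$$Ca^{-2}\big(Y_R^2+R\fm^2/t\big)+O^*\big(a^{-6}Y_R+a^{-8}\fm\big).$$
Its integral over $I$ is $O(T^{2\beta-\eta}\fm^2)+O^*(a^{-2}\fm)\ll\fm^2$.

\medskip\noindent\textbf{The zone $r\ge2R$.} The integrand of $[\dot\cW]$ is
$$[\T]:\na^2\phi+[j]\cdot\na(\p_t\phi+L\nu)+\tfrac12[n]L(\p_t\nu+2\Delta\phi).$$
For $r\le t/16$, only the first term is present, and $\na^2\phi$ has zero angular mean. On the annulus of radius $\varrho$, $\T(u)-\T(Uw_0)$ is $O^*(Y_\varrho)$ in $L^1$, while $\T(Uw_0)-\T(U)$ is radial up to $O^*((\varrho/t)^{1/2}\fm)$. This annulus thus contributes
$$O^*\big(t^{-5/6}\varrho^{-1/2}Y_\varrho+t^{-4/3}\fm\big),$$
where we can replace $Y_\varrho$ by $\fm$ if $\varrho\ge T/40$. By Lemma~\ref{l:led}, the total integral is $O^*(a^{-2}\fm)$.

For $r\ge t/16$, formula~\eqref{dT}, Proposition~\ref{p:wave} and Lemma~\ref{l:nf} give
$$\int[\T]:\na^2\phi=\cT+\int2J\cdot\na|\na\phi_1|^2+N\big(\nu_1\Delta\phi_1-\dv(\na^2\phi_1\na\nu_1)\big)+O^*(t^{-\frac43}\fm).$$
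Here we have used that $\na^2\phi\,\na\theta=O^*(t^{-2})$ in $L^2$, and the integration by parts is performed with a smooth cut-off in $t/16\le r\le t/8$, where the quadratic coefficients are already $O^*(t^{-4/3})$. By~\eqref{W2}, the explicit integral cancels with the last two terms of the integrand, up to $O^*(t^{-4/3}\fm)$. \qed

\section{Transparency - Proof of Proposition~\ref{p:trans}}

By Proposition~\ref{p:wave} $(iii)$, modifying one of the two factors of $\T(w)$ by $O^*(T^{-1/3})$ in $L^2_x$, in quadratic mean over a time $O(T)$, changes $\int_I\cT$ by $O^*(T^{2\sigma/3-1/3}\fm)\ll\fm^2$. We call such errors \emph{harmless}.

By Lemma~\ref{l:nf} and~\eqref{band}, $\phi_2$ and the bands with $\omega\le T^{-1/5-\sigma}$ have second derivatives $\ll1/T$, and can be discarded. The other bands are supported in $T/2\le r\le4T$, up to negligible terms. For them, we can replace $H_2^{(1)}$ by $2J_2$, since the incoming part is negligible. By Lemma~\ref{l:chirp}, the components of $\na^2\phi^S$ are then combinations, with total weight $O(T^\sigma)$, of the waves
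\begin{equation}\label{F}
F=\int e^{i(x\cdot\xi-t\tau)}g(\tau)e^{i\Theta(\tau)}e^{im_0\arg\xi}\,d\xi,\qquad\tau=\Omega(|\xi|),\quad|m_0|\le4,
\end{equation}
and of their conjugates, where $(g,\Theta)$ has the properties of $(g_l,\Theta_l)$. We fix a radial cut-off function $\chi^\ast$, supported in $T/3\le r\le6T$ and equal to $1$ on $2T/5\le r\le5T$. For each band, we set $K:=S^{4\sigma}\le T^{3\sigma}$.

\subsection{High frequencies}

Let $v:=\chi^\ast(w-1)$, and let $v_h$ be the image of $v$ by a smooth Fourier multiplier supported in $|\xi|\ge K/8$. The equation for $w$ and~\eqref{log} give
$$i\p_tv_h+\Delta v_h-2\Re v_h=O(T^{-3/5})\quad\text{in }L^2.$$
Indeed, the nonlinear term $|w-1|^2+N(w-1)$ has a gradient $O^*(\fm^2)$ in the $\ell^2$ sum of the $L^{3/2}$ norms on unit balls, and the error of $U$ is $O(T^{-4/5+2\sigma})$. The term $2\Re v_h$ does not appear in the local conservation of momentum. Therefore
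$$\frac d{dt}\int\na\phi^S\cdot j(v_h)=2\int\ip{\na v_h\otimes\na v_h}:\na^2\phi^S+\int\na\p_t\phi^S\cdot j(v_h)-\frac12\int|v_h|^2\Delta^2\phi^S,$$
up to $O(T^{-7/5+\sigma}\fm)$. The integral over $I$ of the left-hand side, and that of this error, are $\ll\fm^2$. By~\eqref{band}, the last two terms are $O(K^{-1}S^{2\sigma}(\sE+T^{-c}\fm^2)/T)$. The same bound holds for the contribution to $\cT$ of the frequencies of $N$ above $K/8$, and $\sum_SS^{-2\sigma}=o(1)$.

Since $\phi^S$ has frequencies less than $1$, polarization shows that we can insert $P_{\le K}$ in both factors of $\T(w)$. By~\eqref{log} and~\eqref{dj}, we can then replace $\na w$ by $\frac12\na[n]+i\na\Delta^{-1}\dv[j]$ and $N$ by $[n]$, with harmless errors. These functions are images of $z$ and $\bar z$ by multipliers of order zero which shift the angular modes by at most one. We omit these multipliers below.

\subsection{Low frequencies}

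\begin{lem}\label{l:low}
Let $k_0:=T^{-0.57}$. The function $P_{\le k_0}z$ is harmless. For $k_0\le k\le T^{-0.21}$, so is the projection of $P_kz$ on the angular modes $|m|\ge kT^{0.797}$.
\end{lem}

\begin{proof}
We integrate~\eqref{Z} for $Z(u)-Z(V_2)$ from the time $T':=\min(T^{1+4\sigma},T_*)$, at which $\|P_{\le1}z\|_2\ls T^{-1/3}$. The source is $\mathcal D([\T]+\T(U)-\T(V_2))$.

Consider first $P_{\le k_0}$. The density and the momentum of $U$ differ from those of $V_2$ by $(1-\chi_R)\nu_1$ and $\na((1-\chi_R)\phi_1)$, up to a divergence free field, to $O^*(1)$ in $L^1$ and to $O^*(t^{-1/3})$ in $L^2$. For $r>0$, each band is the Laplacian of a wave which is larger by a factor $\omega^{-2}$, and $k_0^2\omega^{-2}\le T^{-0.4}$. Hence $P_{\le k_0}(Z(U)-Z(V_2))$ is $O^*(T^{-1/3})$ on $[T,T']$. By~\eqref{dj}, $[\T]$ contributes $O^*(T'k_0^2\fm)$. The part $O(|W|^2)$ of $\T(U)-\T(V_2)$ on $r\ge t/2$ contributes $O(k_0T^{1/5+C\sigma})$. The rest is $O^*(1)$ in $L^1(r\le1/k_0)$, and $O^*(1/r)$ in $L^2$ on each dyadic annulus beyond. By the dual form of~\eqref{kato}, it contributes $O^*((k_0^3T')^{1/2})$. These three terms are smaller than $T^{-1/3}$.

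For the second statement, functions supported in $r\le T^{0.795}$ have negligible projections, by the decay of $J_m(\varrho)$ for $\varrho\le|m|/2$. On $r\ge T^{0.795}$, the terms which only involve $U$ are smooth in $\theta$, and also have negligible projections. There, $[\T]$ is $O(T^{-0.795}\fm)$ in $L^2$ plus $O(\fm^2)$ in $L^1$. By~\eqref{disp}, it contributes
$$O^*\big(kT'T^{-0.795}\fm+k\sqrt{T'}\,\fm^2\big)\le T^{-1/3}.\qedhere$$
\end{proof}

\subsection{Time of linear evolution}

Let $k_0\le k\ls K$ be dyadic. On $r\ge T/4$, formulae~\eqref{W2} and~\eqref{resfar} show that the errors of $U$ in~\eqref{light} are radial sources, up to $O^*(T^{-4/3})$. We remove the sources by Lemma~\ref{l:nf}, and the rest by Duhamel's formula. This gives a harmless function $z_1$ such that $y:=\chi^\ast P_k(z+z_1)$ solves on $I$
$$(\p_t+iH)y=\chi^\ast P_k\mathcal D[\T]+O(T^{-1+C\sigma}\fm)\quad\text{in }L^2.$$
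On $r\approx T$, $[\T]$ is $O(T^{-4/5+\sigma}\fm)$ in $L^2$ plus $O(\fm^2)$ in $L^1$. In view of~\eqref{disp},
$$\|y(t+s)-e^{-isH}y(t)\|_2\ls T^{C\sigma}\fm\big(|s|\lambda_k+(|s|\lambda_k)^{1/2}\big),\qquad\lambda_k:=T^{-1}+kT^{-\frac45}+k^2T^{-\frac23}.$$
We extend $y$ by zero outside $I$, and we truncate $e^{itH}y$ smoothly to the time frequencies below $\Lambda_k:=T^{C_0\sigma}\lambda_k$. For $C_0$ large, the error is harmless. The truncation preserves the angular modes, and the result is $O(T^{1/2+C\sigma}\fm)$ in $L^2(\R^3)$. It therefore only remains to prove the following lemma.

\begin{lem}\label{l:tri}
Let $F$ be as in~\eqref{F}, with $\omega\ge T^{-1/5-\sigma}$, and let $k_0\le k_1\le k_2\ls K$. Assume that $y_l$ or $\bar y_l$ has its space-time frequencies in $\{|\xi|\approx k_l,\ |\tau-\Omega(|\xi|)|\le\Lambda_{k_l}\}$, and that $\|y_l\|_{L^2(\R^3)}=1$, for $l=1,2$. Given $\zeta\in C_c^\infty(\frac12,4)$, set
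$$\mathcal I:=\int_{\R^3}\zeta(t/T)\,F\,y_1y_2.$$
$(i)$ If $y_1$ only contains angular modes $|m|\ls k_1T^{0.797}$, then $\mathcal I$ is negligible.

\noindent$(ii)$ If $k_1\ge T^{-0.21}$, then $|\mathcal I|\ls T^{-1-1/200}$.
\end{lem}

\subsection{Three-wave resonances - Proof of Lemma~\ref{l:tri}}

In this proof, $\ls$ and $\approx$ hold up to factors $T^{C\sigma}$, and we write $\lambda_1$, $\lambda_2$ for $\lambda_{k_1}$, $\lambda_{k_2}$. We may assume that $k_2\gtrsim\omega$, and that either $k_1\approx k_2$ or $k_2\approx\omega$. The function $y_1$ is an integral of modulated free waves, whose $L^2$ norms have integral $\ls\lambda_1^{1/2}$. It is thus enough to bound, for a free wave $y_1$, the $L^2$ norm of $\zeta Fy_1$ on the frequencies of $\bar y_2$.

\medskip\noindent\textbf{Step 1. The kernel.} We label the two waves by signed time frequencies $\tau_l$ and wave vectors $k(\tau_l)e^{i\theta_l}$, in such a way that the wave vector of $F$ is their sum. Let $\gamma:=|\theta_1-\theta_2|$. The frequency $\tau$ of $F$ is related to $\gamma$ by
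\begin{equation}\label{gam}
4k(\tau_1)k(\tau_2)\sin^2(\gamma/2)=(k(\tau_1)+k(\tau_2))^2-k(\tau)^2.
\end{equation}
Different angular modes $m$ of $y_1$ give orthogonal outputs, and the sign of $\theta_1-\theta_2$ can be absorbed in that of $m$. We compute the Fourier transform of $\zeta Fy_1$ at the time frequency $\tau_2+\lambda$. The time integration forces $\tau=\tau_1+\tau_2+\lambda+\varpi/T$ with $|\varpi|\le T^\sigma$, up to negligible terms. For $|\lambda|\ls\lambda_2$, we have $|\tau-\tau_1-\tau_2|\ls T^{-0.03}k_1k_2\omega$, so that Lemma~\ref{l:geo} in the appendix applies. In particular, $|\p_\tau\gamma|\approx(k_1k_2)^{-1}$. We change variables from $\gamma$ to $\varpi$ and obtain
\begin{equation}\label{red}
|\mathcal I|^2\ls\frac{\lambda_1}{k_1k_2}\,\sup_m\|\cK_m\|^2.
\end{equation}
Here $\cK_m$ maps $L^2(d\tau_1)$ to $L^2(d\tau_2\,d\lambda)$, and its kernel is
$$\cK_m(\tau_1,\tau_2,\lambda)=\int\hat\zeta(\varpi)\,g(\tau)\,e^{i(\Theta(\tau)+m\gamma)}\,\mathfrak a\,d\varpi.$$
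The bounded amplitude $\mathfrak a$ is a smooth function of $\tau_1/k_1$, $\tau_2/k_2$ and $(\tau-\tau_1-\tau_2)/(\tau_1\tau_2(\tau_1+\tau_2))$.

The derivative of the phase in $\tau$ is the resonance time $\ft:=\Theta'(\tau)+m\p_\tau\gamma$. Writing $\hat\zeta$ as an integral and integrating by parts in $\varpi$, we see that $\cK_m$ is negligible unless $T/4\le\ft\le8T$. Since $|\Theta'|\ls\omega^{-3}\ll T$, this requires
\begin{equation}\label{mres}
|m|\approx Tk_1k_2\qquad\text{and}\qquad m\tau_1\tau_2<0.
\end{equation}
As $k_2\gtrsim T^{-1/5}$, statement $(i)$ follows.

\medskip\noindent\textbf{Step 2. Almost orthogonality.} Assume now~\eqref{mres} and $k_1\ge T^{-0.21}$. We set
$$\delta:=(\omega^{-4}+Tk_1k_2\omega)^{-1/2},\qquad\delta_1:=\min\Big(\delta,\frac{k_1}{T\lambda_2}\Big),\qquad\Lambda:=\frac{k_1}{T\delta_1}\ge\lambda_2.$$
Then $\Lambda/k_2\ls T^{-1/2}\ll\omega\min(k_1,\omega)$, so Step 1 remains valid on the larger range $|\lambda|\ls\Lambda$, which we cut off smoothly. The kernel is the product of $e^{i\Upsilon}$, where $\Upsilon$ is the value of $\Theta+m\gamma$ at $\varpi=0$, with a bounded amplitude. This amplitude is smooth at the scale $\delta_1$ in $\tau_1$ and at the scale $\Lambda$ in $\lambda$.

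We have $\p_\lambda\Upsilon=\ft$. By Lemma~\ref{l:geo} $(ii)$ and the inequality $\omega^{-4}\ll T/k_1$, we also have $|\p_{\tau_1}\ft|\approx T/k_1$. Integrations by parts in $\lambda$ show that the kernel of $\cK_m^*\cK_m$ is negligible unless $|\tau_1-\tau_1'|\ls\delta_1$. We can therefore restrict $\tau_1$ smoothly to an interval of length $\delta_1$, with centre $\tau_1^0$.

\medskip\noindent\textbf{Step 3. Detuning.} Let $Q(\tau_2):=\p_{\tau_1}\Upsilon(\tau_1^0,\tau_2,0)$. For fixed $\lambda$, we have
$$\p_{\tau_1}\big(\Upsilon(\tau_1,\tau_2,\lambda)-\Upsilon(\tau_1,\tau_2',\lambda)\big)=Q(\tau_2)-Q(\tau_2')+O(\delta_1^{-1}),$$
because $\Lambda T/k_1=\delta_1^{-1}$ and $\delta_1\le\delta$. The derivatives of order $l\ge2$ of this difference are $O(\delta_1^{-l})$. For fixed $\lambda$, the kernel of $\cK_m\cK_m^*$ is thus bounded by $\delta_1(1+\delta_1|Q(\tau_2)-Q(\tau_2')|)^{-2}$. Let $Y$ be the largest measure of a set $\{|Q-c|\le\delta_1^{-1}\}$. Schur's test and integration in $\lambda$ give $\|\cK_m\|^2\ls\Lambda\delta_1Y=k_1Y/T$. By~\eqref{red},
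\begin{equation}\label{gain}
T^2|\mathcal I|^2\ls T\lambda_1Y/k_2.
\end{equation}

We have $Q'=\Theta''+m\p_{\tau_1}\p_{\tau_2}\gamma$, where $\gamma$ is evaluated at $\tau=\tau_1+\tau_2$. Here $\Theta''=-\frac8\pi\tau^{-4}$, while $\p_{\tau_1}\p_{\tau_2}\gamma\approx-\omega$ by Lemma~\ref{l:geo} $(iii)$. If $\tau_1\tau_2<0$, the two terms have the same sign by~\eqref{mres}. In this case, and also when they have different sizes, $|Q'|\gtrsim\delta^{-2}$ and
$$Y\ls\delta^2/\delta_1\ls\delta+\delta^2T\lambda_2/k_1.$$
Now $\delta^2\le(\omega^4)^{1/5}(Tk_1k_2\omega)^{-4/5}=(Tk_1k_2)^{-4/5}$, and $T\lambda_k\ls T^{2/5-1/50}k^{9/5}$ for $T^{-0.21}\le k\ls1$. The right-hand side of~\eqref{gain} is therefore $\ls T^{-1/50}$.

In the remaining case, $\tau_1\tau_2>0$, $k_2\approx\omega$, $Tk_1\omega^6\approx1$ and $\delta\approx\omega^2$. Then $m<0$, and the two terms of $Q''$ are positive, so that $Q''\gtrsim\omega^{-5}$. Hence
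$$\frac Y{k_2}\ls\Big(\frac{\omega^3}{\delta_1}\Big)^{1/2}\ls\Big(\omega+\frac{\omega^3T\lambda_2}{k_1}\Big)^{1/2}.$$
Write $k_1=T^{-q}$. Since $k_1\ls\omega\approx T^{(q-1)/6}$, we have $\frac17\le q\le0.21$, up to $C\sigma$. In this range, $T\lambda_1\ls T^{(1/5-q)_+}$ and $T\lambda_2\ls T^{0.07}$. The exponent of $T$ in the right-hand side of~\eqref{gain} is at most
$$\Big(\frac15-q\Big)_++\max\Big(\frac{q-1}{12},\ \frac{3q}4-0.215\Big)\le-\frac1{70}.$$
For $\sigma$ small, this proves $(ii)$, and completes the proof of Proposition~\ref{p:trans}. \qed

\appendix
\numberwithin{lem}{section}
\section{Geometry of the resonant set}

We study here the angle $\gamma\in(0,\pi)$ defined by~\eqref{gam}. We write
$$\tau_1=x+\frac s2,\qquad\tau_2=-x+\frac s2,\qquad\tau=s\,(1+\mu\tau_1\tau_2).$$

\begin{lem}\label{l:geo}
There exist $c,C>0$ such that the following holds for $0<s\le c\ip x^{-C}$ and $|\mu|\le c\ip x^{-C}$. The sign $\approx$ allows factors $\ip x^{C}$.

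$(i)$ We have $\gamma=s\,\Gamma(\tau_1,\tau_2,\mu)$, where $\Gamma\approx1$ is analytic, with derivatives of order $l$ bounded by $C_l\ip x^{Cl}$.

$(ii)$ We have $-\tau_1\tau_2\,\p_\tau\gamma\approx1$. For fixed $\mu$, $|\p_{\tau_1}\log|\p_\tau\gamma||\approx1/|\tau_1|$.

$(iii)$ For $\mu=0$, $\p_{\tau_1}\p_{\tau_2}\gamma=-s\,\Gamma_2(\tau_1,\tau_2)$, where $\Gamma_2\approx1$ is analytic.
\end{lem}

\begin{proof}
The function $k(\tau)=\tau(1+\sqrt{1+\tau^2})^{-1/2}$ is odd and holomorphic for $|\Im\tau|<1$. The expression $k(\tau_1)+k(\tau_2)-k(s)$ is divisible by $s\tau_1\tau_2$, and $k(\tau_1)+k(\tau_2)+k(s)$ is divisible by $s$. Hence $s^{-2}\sin^2(\gamma/2)$ is holomorphic in $(\tau_1,\tau_2,\mu)$, with polynomial bounds. It is then enough to check the lower bounds at $s=\mu=0$.

Let $k=k(x)$ with $x>0$, $\kappa:=1+k^2$ and $p:=\frac12-k'^2$. We have
$$k'^2=\frac{1+\kappa}{4\kappa^2},\qquad p=\frac{k^2(2\kappa+1)}{4\kappa^2},\qquad k''=-\frac{k(\kappa+2)}{4\kappa^3}.$$
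For $\mu=0$, we expand~\eqref{gam} using $k(s)^2=\frac12s^2-\frac18s^4+O(s^6)$. This gives $\gamma=As+A_3s^3+O(s^5)$, where
$$A=\frac{\sqrt p}k=\frac{\sqrt{2\kappa+1}}{2\kappa},\qquad A_3=-\frac A2\Big(\frac1{8p}+\frac{k'k'''}{12p}+\frac{kk''-k'^2}{4k^2}-\frac p{12k^2}\Big).$$
This proves $(i)$.

Differentiating~\eqref{gam}, we find $\p_\tau\gamma=-k(\tau)k'(\tau)/(k(\tau_1)k(\tau_2)\sin\gamma)$. This gives the first part of $(ii)$, and the second one when $\tau_1$ is small. For $\mu=0$, this expression is even in $s$, and equals $1/(2k^2A)$ at $s=0$. Since $k^2A=\frac12(1-\frac1\kappa)\sqrt{2\kappa+1}$ has a positive derivative in $\kappa$, $(ii)$ follows.

Finally, $\p_{\tau_1}\p_{\tau_2}=\p_s^2-\frac14\p_x^2$, and $\gamma$ is odd in $s$ for $\mu=0$. At $s=0$, we therefore have $-\Gamma_2=6A_3-\frac14A''$, with
$$\frac{A''}A=-\frac{k''^2+k'k'''}p-\frac{k'^2k''^2}{p^2}-\frac{k''}k+\frac{2k'^2}{k^2}+\frac{2k'^2k''}{pk}.$$
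The terms in $k'''$ cancel, and since $p+k'^2=\frac12$, we obtain
$$-\Gamma_2=\frac A8\Big(\Big(\frac1k-\frac{k''}p\Big)^2-\frac3p\Big)=\frac A2\cdot\frac{(\kappa^2+\kappa+1)^2-3\kappa^4(2\kappa+1)}{k^2\kappa^2(2\kappa+1)^2}.$$
We have $(\kappa^2+\kappa+1)^2\le9\kappa^4$ and $3\kappa^4(2\kappa+1)=9\kappa^4+6\kappa^4k^2$. Hence $\Gamma_2\ge A/3$, and this extends to $x=0$ by continuity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJS} F.~Bethuel, R.~L. Jerrard and D.~Smets, On the NLS dynamics for infinite energy vortex configurations on the plane, \emph{Rev. Mat. Iberoam.} 24 (2008).

\bibitem{BS} F.~Bethuel and D.~Smets, A remark on the Cauchy problem for the 2D Gross-Pitaevskii equation with nonzero degree at infinity, \emph{Differential Integral Equations} 20 (2007).

\bibitem{BW} H.~Brezis and S.~Wainger, A note on limiting cases of Sobolev embeddings and convolution inequalities, \emph{Comm. Partial Differential Equations} 5 (1980).

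\bibitem{CEQ} X.~Chen, C.~M. Elliott and T.~Qi, Shooting method for vortex solutions of a complex-valued Ginzburg-Landau equation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 124 (1994).

\bibitem{CJ} J.~E. Colliander and R.~L. Jerrard, Vortex dynamics for the Ginzburg-Landau-Schr\"odinger equation, \emph{Int. Math. Res. Not.} (1998).

\bibitem{dPJM} M.~del Pino, R.~Juneman and M.~Musso, Vortex dynamics for the Gross-Pitaevskii equation, arXiv:2507.18590.

\bibitem{GPS} P.~Gravejat, E.~Pacherie and D.~Smets, On the stability of the Ginzburg-Landau vortex, \emph{Proc. Lond. Math. Soc.} 125 (2022). Statements are numbered as in the arXiv version of June 2021.

\bibitem{GNT} S.~Gustafson, K.~Nakanishi and T.-P. Tsai, Global dispersive solutions for the Gross-Pitaevskii equation in two and three dimensions, \emph{Ann. Henri Poincar\'e} 8 (2007).

\bibitem{JS} R.~L. Jerrard and D.~Spirn, Refined Jacobian estimates and Gross-Pitaevsky vortex dynamics, \emph{Arch. Ration. Mech. Anal.} 190 (2008).

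\bibitem{Ka} T.~Kato, On nonlinear Schr\"odinger equations, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 46 (1987).

\bibitem{KPV} C.~E. Kenig, G.~Ponce and L.~Vega, Oscillatory integrals and regularity of dispersive equations, \emph{Indiana Univ. Math. J.} 40 (1991).

\bibitem{Kl} V.~I. Klyatskin, Sound radiation by a system of vortices, \emph{Fluid Dynamics} 1 (1966).

\bibitem{KBT} G.~Krstulovic, M.~Brachet and E.~Tirapegui, Radiation and vortex dynamics in the nonlinear Schr\"odinger equation, \emph{Phys. Rev. E} 78 (2008), 026601.

\bibitem{LM} L.~Lassoued and P.~Mironescu, Ginzburg-Landau type energy with discontinuous constraint, \emph{J. Anal. Math.} 77 (1999).

\bibitem{Li} M.~J. Lighthill, On sound generated aerodynamically I, \emph{Proc. Roy. Soc. London Ser. A} 211 (1952).

\bibitem{LX} F.-H. Lin and J.~X. Xin, On the incompressible fluid limit and the vortex motion law of the nonlinear Schr\"odinger equation, \emph{Comm. Math. Phys.} 200 (1999).

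\bibitem{Ma} Y.~Martel, Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg-de Vries equations, \emph{Amer. J. Math.} 127 (2005).

\bibitem{MR} Y.~Martel and P.~Rapha\"el, Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem{Me} F.~Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990).

\bibitem{Mo} C.~S. Morawetz, Time decay for the nonlinear Klein-Gordon equation, \emph{Proc. Roy. Soc. London Ser. A} 306 (1968).

\bibitem{OS1} Yu.~N. Ovchinnikov and I.~M. Sigal, The Ginzburg-Landau equation III. Vortex dynamics, \emph{Nonlinearity} 11 (1998), 1277--1294.

\bibitem{OS2} Yu.~N. Ovchinnikov and I.~M. Sigal, Long-time behaviour of Ginzburg-Landau vortices, \emph{Nonlinearity} 11 (1998), 1295--1309.

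\bibitem{Ro} M.~N. Rosenbluth, Parametric instabilities in inhomogeneous media, \emph{Phys. Rev. Lett.} 29 (1972).

\bibitem{Sh} J.~Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem{ZS} V.~E. Zakharov and E.~I. Schulman, Degenerative dispersion laws, motion invariants and kinetic equations, \emph{Physica D} 1 (1980).

\end{thebibliography}

\end{document}
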